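\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\E}{E}

\title{Undirected Shortest Paths Can Be Approximated\\ in Nearly Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Connectivity in an undirected graph can be decided in logarithmic space, but computing distances is NL-complete. To our knowledge, Savitch's $O(\log^2 n)$ has remained the best space bound even for a constant-factor approximation. We show that a $(1+\epsilon)$-approximate shortest path in a weighted undirected graph can be found deterministically in space $O(\log n\,(\log\log n+\log(1/\epsilon)))$. For constant $\epsilon$ this is within a $\log\log n$ factor of logarithmic space, and for $\epsilon\le 1/\log n$ it cannot be improved without improving Savitch's theorem. The algorithm evaluates a family of interlocking Thorup-Zwick hopsets without storing them, and its analysis builds on that of Huang and Pettie~\cite{HP19}. The same construction gives an EREW PRAM algorithm whose running time obeys the same bound.
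\end{abstract}

\section{Introduction}

Consider an $n$-vertex undirected graph $G=(V,E,w)$ with nonnegative edge lengths, given on a read-only tape. We write $\dist_G(u,v)$ for the distance between $u$ and $v$, and $\dist_G^{(h)}(u,v)$ for the least length of a $u$--$v$ walk with at most $h$ edges. An $s$--$t$ path has \emph{stretch} $1+\epsilon$ if its length is at most $(1+\epsilon)\dist_G(s,t)$. We ask how many bits of work space are needed to write such a path on a write-only tape.

\paragraph{Background.}
Savitch's algorithm~\cite{Sav70} solves directed reachability, and computes exact distances, in space $O(\log^2 n)$. For \emph{undirected connectivity} this bound was lowered by Nisan, Szemer\'edi, and Wigderson~\cite{NSW92}, by Armoni, Ta-Shma, Wigderson, and Zhou~\cite{ATWZ00}, and by Trifonov~\cite{Tri08}, and Reingold~\cite{Rei08} reached the optimal $O(\log n)$. Murtagh, Reingold, Sidford, and Vadhan~\cite{MRSV17} later solved Laplacian systems in nearly logarithmic space.

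Shortest paths did not follow. The exact problem is NL-complete even in unweighted undirected graphs; see Tantau's study of logspace approximability~\cite{Tan07}. Logspace algorithms are known for special classes: an exact one for series-parallel graphs~\cite{JT07}, for example, and an approximation scheme for graphs of bounded independence number~\cite{NT05}. The connectivity algorithms can produce a path, but they give no nontrivial bound on its stretch. This leaves open whether \emph{approximate} undirected distances are about as easy as connectivity, or require the same $\log^2 n$ space that we spend on exact ones. We know of no earlier algorithm for general undirected graphs with constant stretch and $o(\log^2 n)$ space. Table~\ref{table:space} summarizes the situation.

\renewcommand{\arraystretch}{1.3}
\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Authors} & \textbf{Space} & \textbf{Stretch}\\\hline
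Savitch~\cite{Sav70} & $O(\log^2 n)$ & $1$\\\hline
Nisan, Szemer\'edi, and Wigderson~\cite{NSW92} & $O(\log^{3/2} n)$ & connectivity only\\\hline
Armoni et al.~\cite{ATWZ00} & $O(\log^{4/3} n)$ & connectivity only\\\hline
Trifonov~\cite{Tri08} & $O(\log n\log\log n)$ & connectivity only\\\hline
Reingold~\cite{Rei08} & $O(\log n)$ & connectivity only\\\hline\hline
\textbf{New} & $O(\log n\,(\log\log n+\log(1/\epsilon)))$ & $1+\epsilon$\\\hline
\end{tabular}
\caption{Deterministic space bounds for path problems in general undirected graphs.}\label{table:space}
\end{table}

\paragraph{Hopsets and Space.}
A $(\beta,\epsilon)$-hopset~\cite{Coh00} is a set of extra edges that shortens no distance and gives every connected pair a path with at most $\beta$ edges and stretch $1+\epsilon$. Given one, Savitch's recursion needs only $\log\beta$ levels. The difficulty is to compute the lengths of the hopset edges. The usual method handles one distance scale after another. It amounts to logarithmically many nested squarings, each of which keeps a vertex name on the stack, so nothing is saved.

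Huang and Pettie~\cite{HP19}, and independently Elkin and Neiman~\cite{EN19}, showed that Thorup and Zwick's emulator~\cite{TZ06} is a hopset, although its definition mentions no distance scale. The vertices are sampled into layers, and each is joined to its \emph{bunch}, the vertices of its layer that are nearer than the next layer. The analysis in~\cite{HP19} rests on a dichotomy: a few hops either carry us along the path or bring us cheaply to the next layer. In the second case, everything between the first and the last such visit is left to that layer. Huang and Pettie also make the sizes of the layers decay geometrically, so that the number of layers drops out of the total.

We use these ideas to save space. Our recursion runs over layers instead of scales, and it only moves between vertices that lie in a common small bunch. Such a move can be recorded, and later undone, with far fewer than $\log n$ bits. Geometric decay then keeps the total length of these records small.

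\paragraph{New Results.}
Approximate distances turn out to be almost as easy as connectivity.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an undirected graph $G$ with nonnegative integer lengths of $n^{O(1)}$ bits, vertices $s,t$, and $\epsilon\in[1/n,1]$, outputs an $s$--$t$ path of stretch $1+\epsilon$ or reports that $s$ and $t$ are disconnected. It uses space $O(\log n\,(\log\log n+\log(1/\epsilon)))$.
\end{theorem}

For $\epsilon\le 1/\log n$ the bound is $O(\log n\log(1/\epsilon))$. A standard reduction shows that any asymptotic improvement in this range would carry over to all of NL.

\begin{theorem}\label{thm:barrier} (cf.~\cite{Wig92})
Let $\epsilon(n)\ge 1/n$ be computable in space $O(\log n)$ and tend to $0$. If distances in unweighted undirected graphs can be $(1+\epsilon(n))$-approximated in deterministic space $o(\log n\log(1/\epsilon(n)))$, then directed reachability can be decided in deterministic space $o(\log^2 n)$.
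\end{theorem}

On an EREW PRAM, repeated squaring takes $O(\log^2 n)$ time. Our construction improves this bound as well.

\begin{theorem}\label{thm:erew}
For undirected graphs with nonnegative integer lengths at most $n^{O(1)}$, and $\epsilon\in[1/n,1]$, a randomized EREW PRAM with $n^{O(1)}$ processors can $(1+\epsilon)$-approximate all distances, with high probability, in time $O(\log n\,(\log\log n+\log(1/\epsilon)))$.
\end{theorem}

\begin{remark}
Several other ingredients are borrowed. Keeping a single vertex in a global register and only edge labels on the stack is the technique of~\cite{Rei08,Tri08}. The way our levels depend on one another resembles the concurrent threads in Chong, Han, and Lam's minimum spanning tree algorithm~\cite{CHL01}. Squaring a graph while keeping only nearest neighbors appears in Censor-Hillel et al.~\cite{CDKL21}. Bui et al.~\cite{BCCDL24} build skeleton graphs from nearest neighbors, with a constant-factor loss, and use a geometric progress argument like the one in Lemma~\ref{lem:dichotomy}. Lemma~\ref{lem:hierarchy} adapts the alphabet reduction of Gopalan et al.~\cite{GMRTV12}; see also~\cite{CRSW13}.
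\end{remark}

\section{The Construction}

We define a circuit whose gates are sparse graphs, bound the space needed to evaluate it, and then bound its stretch. Logarithms are in base $2$, and $n$ exceeds a suitable constant. Until the proof of Theorem~\ref{thm:main}, all edge lengths of $G$ are integers in $[1,n^4]$.

Let $\ell=\lceil\log n\rceil$, let $B=2^\lambda$ be the least power of two that is at least $(\ell/\epsilon)^{20}$, let $L$ be the least integer with $B^L\ge n$, and let $q=\lceil\log L\rceil$. Thus
\[
\lambda=\Theta(\log\log n+\log(1/\epsilon)),\qquad \lambda L=O(\log n),\qquad 1\le L\le \ell .
\]
A \emph{hierarchy} is a sequence $V=V_0\supseteq V_1\supseteq\cdots\supseteq V_L=\emptyset$. We set $V_i=V$ for $i<0$. Let $\rho_j(v)=\dist_G(v,V_j)$, which is $\infty$ if $v$ cannot reach $V_j$. For connected $x,y$ we have $\rho_j(y)\ge\rho_j(x)-\dist_G(x,y)$. For a \emph{level} $j\in[1,L]$ and a \emph{width} $a\in\{1,2,4,\ldots\}$, define the bunch
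\[
\B_{j,a}(v)=\{u\in V_{j-a}\mid \dist_G(v,u)<\rho_j(v)\}.
\]
The hierarchy is \emph{good} if $|\B_{j,a}(v)|\le B^{3a}$ for all $j$, $a$, and $v$. The values $\rho_j$ and the bunches appear only in the analysis.

The circuit uses one operation. Let $X$ and $Y$ be weighted undirected graphs on $V$. Each $u\in V_{j-a}$ makes a list of the vertices $v\in V_{j-a}\setminus\{u\}$ for which $\dist^{(2)}_{X\cup Y}(u,v)$ is finite, in increasing order of this value, with ties broken by name. The graph
\[
\Phi_{j,a}(X,Y)
\]
contains the edge $(u,v)$, with length $\dist^{(2)}_{X\cup Y}(u,v)$, if \emph{each} of $u,v$ is among the first $B^{3a}$ entries of the other's list. We call it a \emph{gate} of width $a$ with inputs $X$ and $Y$. Whether or not the hierarchy is good, it is undirected and has maximum degree at most $B^{3a}$. Let $\Phi^*_{j,a}(X,Y)$ be the graph $Z_{3\lambda}$, where $Z_1=\Phi_{j,a}(X,Y)$ and $Z_{\tau+1}=\Phi_{j,a}(Z_\tau,Z_\tau)$.

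We define \emph{skeletons} $S_{j,a}$, \emph{closures} $C_{j,a}$, and intermediate graphs $H_{j,a}$ as follows.
\begin{align*}
S_{j,a}&=\Phi_{j,a}(G,G) &&\text{for } a\ge j,\\
H_{j,a}&=\Phi^*_{j,2a}(S_{j,2a},\,C_{j-a,a}) &&\text{for } a<j,\\
S_{j,a}&=\Phi_{j,a}(H_{j,a},H_{j,a}) &&\text{for } a<j,\\[4pt]
C_{j,1}&=\Phi^*_{j,1}(S_{j,1},S_{j,1}),\\
C_{j,2a}&=\Phi^*_{j,2a}(H_{j,a},\,C_{j,a}) &&\text{for } a<j,\\
C_{j,2a}&=C_{j,a} &&\text{for } a\ge j.
\end{align*}
The levels are defined in increasing order. Within a level, $S$ and $H$ are defined by decreasing width, and then $C$ by increasing width. The gates in the first line are the \emph{leaves}, and the output is $C_{L,2^q}$. Every edge of every gate stands for a walk in $G$ with the same ends and the same length, so no distance is ever underestimated.

Both $S_{j,a}$ and $C_{j,a}$ have all their edges inside $V_{j-a}$. They serve the pairs that are much closer to each other than to $V_j$: the skeleton joins such a pair by a short walk, and the closure by a single edge. Level $j$ is thus a hopset of Thorup-Zwick type on the layers $\cdots\supseteq V_{j-4}\supseteq V_{j-2}\supseteq V_{j-1}$, whose bunch edges are supplied by earlier levels. Its sampling ratios are doubly exponential, as in~\cite{TZ06,HP19}, but here the largest ratio is at the bottom.

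\subsection{Space Analysis}

A random hierarchy is good with high probability, but it is too large to store. We first show that a short description suffices.

\begin{lemma}\label{lem:hierarchy}
There is a family of hierarchies, indexed by seeds of $O(\log n\log\log n)$ bits, such that for every $G$ some member is good. Given the seed, membership in $V_i$ can be tested in space $O(\log n)$.
\end{lemma}

\begin{proof}
We use the following result of Naor and Naor~\cite{NN93} and Alon et al.~\cite{AGHP92}. A string of $N$ bits, any $\kappa$ of which are within statistical distance $\eta$ of uniform, can be generated from a uniform seed of $O(\log N+\kappa+\log(1/\eta))$ bits. Each bit is computable in space linear in the seed length.

Let $U=B^L=n^{O(1)}$, and add dummy elements to $V$ to obtain the set $[U]=\{1,\ldots,U\}$. Put $M_{-1}=1$ and $M_\tau=B^{2^\tau}$ for $\tau\in[0,q]$, so that $U\le M_q\le U^2$. Let $k_\tau$ be the least even integer with $M_\tau^{k_\tau}\ge U^{40}$. Then $k_\tau\le 42\ell$ and $M_\tau^{k_\tau}\le U^{44}$. Independently for each $\tau\in[0,q]$, choose a function
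\[
f_\tau:[U]\times[M_{\tau-1}]\to[M_\tau]
\]
any $k_\tau$ values of which are within distance $M_\tau^{-4k_\tau}$ of uniform. Each function needs a seed of $O(\log n)$ bits. For $v\in[U]$ let $y_{-1}=1$, $y_\tau=f_\tau(v,y_{\tau-1})$, and $g(v)=y_q$. For $i\in[1,L-1]$, call $v$ \emph{$i$-sampled} if $g(v)\le M_q/B^i$, and let $V_i$ be the set of $i$-sampled real vertices.

Fix $i\in[1,L-1]$ and a set $A\subseteq[U]$ of size $B^{i+1}$. We claim that $A$ has between $B/2$ and $2B$ $i$-sampled elements, except with probability $3(q+1)U^{-5}$. Define
\[
A_q=A\times[M_q/B^i],\qquad A_{\tau-1}=\{(v,y)\mid (v,f_\tau(v,y))\in A_\tau\},\qquad \mu_\tau=|A_\tau|/M_\tau .
\]
Then $\mu_q=B$, and $\mu_{-1}$ is the number of $i$-sampled elements of $A$. Reveal $f_q,f_{q-1},\ldots,f_0$ in this order, and suppose that $A_\tau$ has been determined and $\mu_\tau\in[B/2,2B]$. Write $k=k_\tau$ and $M=M_\tau$.

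At most $2BM$ elements $v$ occur in $A_\tau$, so $|A_{\tau-1}|$ is a sum of at most $M^4$ indicators, each depending on a different value of $f_\tau$. If $f_\tau$ were uniformly random, the sum would have mean $\nu=\mu_\tau M_{\tau-1}\ge\sqrt M$, and its $k$th central moment would be at most $k^k\nu^{k/2}$. To see this, expand the power and group the terms by the partition of the $k$ factors into equal indices. A partition with a singleton contributes $0$, and any other contributes at most $\nu^{k/2}$. Under the actual distribution of $f_\tau$, each of the at most $M^{4k}$ terms changes by at most $2M^{-4k}$. Hence $\E[(|A_{\tau-1}|-\nu)^k]\le 3k^k\nu^{k/2}$, and by Markov's inequality,
\[
\Pr\big[\,|\mu_{\tau-1}-\mu_\tau|>\mu_\tau/\ell\,\big]\le 3\left(\frac{k\ell}{\sqrt\nu}\right)^k\le 3M^{-k/8}\le 3U^{-5}.
\]
Here we used $k\ell\le 42\ell^2\le B^{1/8}\le M^{1/8}$. Since $(1\pm1/\ell)^{q+1}\in[1/2,2]$, the claim follows.

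For each vertex $v$, sort $[U]$ by distance from $v$, with the dummies last. For each $i\in[1,L-1]$, cut this order into \emph{$i$-blocks} of size $B^{i+1}$. There are at most $nU$ blocks in all, so for some seed every $i$-block has between $B/2$ and $2B$ $i$-sampled elements. Fix such a seed.

Every vertex $u$ with $\dist_G(v,u)<\rho_j(v)$ is among the first $B^{j+1}$ elements in $v$'s order. This is trivial for $j=L$. For $j<L$, the first $j$-block contains either a vertex of $V_j$, which $u$ must precede, or a dummy, which all real vertices precede. If $j-a\le 0$ we get $|\B_{j,a}(v)|\le B^{j+1}\le B^{3a}$. Otherwise the bunch is covered by $B^a$ of the $(j-a)$-blocks, so $|\B_{j,a}(v)|\le 2B^{a+1}\le B^{3a}$.
\end{proof}

The next two lemmas hold for every seed. A \emph{chain} is a sequence of gates, each an input of the one before.

\begin{lemma}\label{lem:width}
On any chain starting at $C_{L,2^q}$, the widths of the non-leaf gates sum to at most $35\lambda L=O(\log n)$.
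\end{lemma}

\begin{proof}
Let $T(X)$ be the largest such sum over chains starting at $X$, divided by $7\lambda$. Leaves have $T=0$, and $T(C_{j,1})\le 1+T(S_{j,1})$. The operation $\Phi^*_{j,2a}$ consists of $3\lambda$ gates of width $2a$, so for $a<j$,
\begin{align*}
T(H_{j,a})\le T(S_{j,a})&\le a+\max\{T(S_{j,2a}),\,T(C_{j-a,a})\},\\
T(C_{j,2a})&\le a+\max\{T(H_{j,a}),\,T(C_{j,a})\}.
\end{align*}
By induction in the order of definition, $T(S_{j,a})\le\max\{0,3j-a\}$ and $T(C_{j,a})\le 3j+a$. Indeed, the first right-hand side is at most $a+\max\{3j-2a,\,3(j-a)+a\}=3j-a$, the second is at most $3j+2a$, and the remaining cases are immediate. Thus $T(C_{L,2^q})\le 3L+2^q\le 5L$.
\end{proof}

In particular, chains have $O(\log n)$ gates. A gate at most doubles the largest edge length, so all edge lengths have $O(\log n)$ bits.

If $(u,v)$ is an edge of a gate $Z$, its \emph{port} at $u$ is the position of $v$ in $u$'s list. The algorithm has one global register $R$ that holds a vertex $u$, and it accesses $Z$ through two procedures.
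\begin{itemize}\setlength{\itemsep}{0pt}
\item $\mathsf{move}_Z(p)$ finds the edge $(u,v)$ with port $p$ at $u$, overwrites $R$ with $v$, and returns the port of this edge at $v$. If there is no such edge, it says so and leaves $R$ unchanged.
\item $\mathsf{bit}_Z(p,b)$ returns bit $b$ of the length of that edge and leaves $R$ unchanged.
\end{itemize}
A move is undone by calling $\mathsf{move}_Z$ on the port it returned. This is why a gate keeps an edge only when both ends rank it highly: the return port is then as short as the outgoing one.

\begin{lemma}\label{lem:space}
Given the seed, both procedures for $C_{L,2^q}$ can be executed in space $O(\lambda\log n)$. A move can also print the walk in $G$ that its edge stands for.
\end{lemma}

\begin{proof}
The procedures for a leaf, and the test whether $R\in V_i$, run directly in space $O(\log n)$. They make no recursive calls, so they can all share one scratch area. We show that a non-leaf gate $Z=\Phi_{j,a}(X,Y)$ needs a stack frame of only $O(a\lambda)$ bits. Lemma~\ref{lem:width} then gives the bound.

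The name of the gate takes $O(\log\log n)=O(\lambda)$ bits, and so does a bit position in a vertex name or an edge length. The inputs $X,Y$ have width at most $2a$, so their ports take $O(a\lambda)$ bits. Let $u$ be the vertex in $R$. A \emph{route} is a sequence of at most four ports, each tagged with $X$ or $Y$. We can follow a route from $u$ by recursive moves, saving the return ports, and then retrace it. In this way we can learn whether the route exists, whether it ends in $V_{j-a}$, any one bit of the name of its end, or any one bit of the length of one of its edges. Afterwards $R$ again holds $u$. Repeating this for each bit position, with a constant number of counters and carry bits, we can compare the names of the ends of two routes, and add and compare lengths. No name or length is ever stored in the frame.

Let $x$ be $u$ or the end of a route of at most two edges from $u$. Call a route of at most two edges from $x$ \emph{canonical} if it ends in $V_{j-a}\setminus\{x\}$ and is lexicographically first among the shortest such routes with the same end. Canonical routes correspond one-to-one to the entries of $x$'s list. The position of an entry is one plus the number of canonical routes with a smaller pair (length, name of the end). Both canonicity and position can be computed by a constant number of nested loops over routes, using $O(a\lambda)$ bits.

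To execute either procedure on port $p\le B^{3a}$, check that $u\in V_{j-a}$ and find the canonical route $\pi$ from $u$ with position $p$. Then find the canonical route from the end of $\pi$ back to $u$, and compute its position $p'$. The edge exists exactly when $\pi$ exists and $p'\le B^{3a}$. The procedure $\mathsf{bit}_Z$ returns the requested bit of the length of $\pi$. The procedure $\mathsf{move}_Z$ follows $\pi$ one last time, discards the return ports, and returns $p'$. To print the walk, we pass a flag to the moves of this last traversal only. A flagged move at a leaf prints its one or two edges of $G$.
\end{proof}

\subsection{Stretch Analysis}

From now on the hierarchy is good. Call $u$ and $v$ \emph{$j$-close} if
\[
4\dist_G(u,v)<\min\{\rho_j(u),\rho_j(v)\}.
\]
Every connected pair is $L$-close, since $V_L=\emptyset$.

Here is the idea of the proof. Suppose we have a short walk through $V_{j-2a}$ and want one through $V_{j-a}$. From a vertex $x$ of the walk, the closure of level $j-a$ lets us advance by $\Omega(\rho_{j-a}(x))$ in two hops. If $r$ such strides do not finish the walk, then the shortest of them starts at a vertex whose distance to $V_{j-a}$ is an $O(1/r)$ fraction of the ground covered, and we can afford a detour to $V_{j-a}$. This is the dichotomy of~\cite{HP19}. We must also check that the gates do not discard the edges we need, and that the errors of the skeleton and the closure do not multiply. If they did, the error would grow exponentially with the level.

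Set
\[
\delta=\frac{\epsilon}{4\ell^2},\qquad \gamma=1+\delta,\qquad r=\lceil 48/\delta\rceil,\qquad \alpha_j=\gamma^{\,jq(q+1)} .
\]
Since $Lq(q+1)\le\ell^2$, we have $1=\alpha_0\le\alpha_L\le e^{\epsilon/4}\le 1+\epsilon/2<2$.

\begin{theorem}\label{thm:stretch}
For every level $j$, every width $a$, and all distinct $j$-close $u,v\in V_{j-a}$, the graph $C_{j,a}$ contains the edge $(u,v)$ with length at most $\alpha_j\dist_G(u,v)$.
\end{theorem}

We will use the following observation repeatedly. If $u,v$ are $j$-close at distance $d$, then every vertex of a $u$--$v$ walk of length at most $2d$ is within distance $d$ of $u$ or $v$. Therefore
\begin{equation}\label{eq:far}
\rho_j(x)>3d\quad\text{for every vertex $x$ of such a walk.}
\end{equation}
The next lemma shows that the gates preserve walks of this kind.

\begin{lemma}\label{lem:keep}
Let $X,Y$ be gates or $G$ itself, and let $u,v\in V_{j-a}$ be distinct.
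\begin{enumerate}[(i)]
\item If $\dist^{(2)}_{X\cup Y}(u,v)<\min\{\rho_j(u),\rho_j(v)\}$, then $(u,v)$ is an edge of $\Phi_{j,a}(X,Y)$.
\item Let $Q$ be a $u$--$v$ walk in $X\cup Y$ with at most $B^3$ edges and length $w(Q)$. If every vertex $x$ of $Q$ lies in $V_{j-a}$ and has $\rho_j(x)>w(Q)$, then $\Phi^*_{j,a}(X,Y)$ contains $(u,v)$ with length at most $w(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $v$ and all its predecessors in $u$'s list belong to $\B_{j,a}(u)$, because distances are not underestimated. So $v$ is among the first $B^{3a}$ entries, and the same holds for $u$ in $v$'s list.

For (ii), we show that every subwalk of $Q$ with distinct ends and at most $2^\tau$ edges is matched by an edge of $Z_\tau$ with the same ends and no greater length. For $\tau=1$ this is (i). For larger $\tau$, split the subwalk into two parts with at most $2^{\tau-1}$ edges each. Each part is closed or is matched by an edge of $Z_{\tau-1}$, so (i) applies again.
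\end{proof}

Fix a level $j$, assume Theorem~\ref{thm:stretch} for all lower levels, and let $\alpha=\alpha_{j-1}$. To keep errors from multiplying, we charge every edge in advance for the error of the lower levels. The \emph{cost} of an edge $e=(x,y)$ of length $w(e)$ is
\[
\max\{w(e),\ \alpha\dist_G(x,y)\},
\]
and the cost of a walk is the sum over its edges. An $x$--$y$ walk costs at least its length, and at least $\alpha\dist_G(x,y)$. Hence replacing it by one edge does not raise the cost if that edge is no longer than the walk, or no longer than $\alpha\dist_G(x,y)$.

\begin{lemma}\label{lem:dichotomy}
Let $a<j$ and $\gamma\sigma\le 2$. Suppose that all $j$-close $u,v\in V_{j-2a}$ are joined in $S_{j,2a}$ by a walk of cost at most $\sigma\dist_G(u,v)$. Then all such $u,v$ are joined in $H_{j,a}$ by a walk of cost at most $\gamma\sigma\dist_G(u,v)$ whose internal vertices lie in $V_{j-a}$.
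\end{lemma}

\begin{proof}
Write $S=S_{j,2a}$, $C=C_{j-a,a}$, and $\rho=\rho_{j-a}$. All edges of $S\cup C$ lie inside $V_{j-2a}$.

\medskip\noindent\emph{Strides.}
Let $P$ be a walk in $S$, and suppose we stand at a vertex $x$ before its end. Let $y$ be the last vertex of $P$ such that the part of $P$ from $x$ to $y$ costs at most $\rho(x)/6$. If $y\ne x$ then $0<\dist_G(x,y)\le\rho(x)/6$ and $\rho(y)\ge 5\rho(x)/6$, so $x$ and $y$ are $(j-a)$-close. By the induction hypothesis, $C$ then contains $(x,y)$ with length at most $\alpha\dist_G(x,y)$. A \emph{stride} goes from $x$ to $y$ by this edge, or stays put if $y=x$, and then takes the next edge of $P$ if there is one.

Successive strides cover $P$. Each uses at most two edges of $S\cup C$ and costs no more than the part of $P$ it covers. Each stride except the last covers a part of cost more than $\rho(x)/6$, where $x$ is its starting vertex.

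\medskip\noindent\emph{Reaching the next layer.}
We claim that if $x\in V_{j-2a}$ and $\rho_j(x)>10\rho(x)$, then $S\cup C$ contains a walk from $x$ to $V_{j-a}$ with cost at most $4\rho(x)$ and at most $240\ell$ edges.

If $\rho(x)=0$ then $x\in V_{j-a}$. Otherwise let $p$ be a nearest vertex of $V_{j-a}$. As $\rho_j(p)>9\rho(x)$, the pair $x,p$ is $j$-close, so $S$ has an $x$--$p$ walk of cost at most $2\rho(x)$. Cut it off at its first vertex $x'$ with $\rho(x')\le\rho(x)/2$, and cover it by strides. All but the last cover more than $\rho(x)/12$, so there are at most $24$ of them. We thus reach $x'$ with at most $48$ edges and cost at most $2\rho(x)$. Moreover $\rho_j(x')>8\rho(x)\ge 10\rho(x')$, so the argument can be repeated from $x'$. The value of $\rho$ is an integer below $n^5$ and at least halves each time, so it reaches $0$ within $5\ell$ repetitions. The costs form a geometric series with sum at most $4\rho(x)$. This proves the claim.

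\medskip\noindent\emph{Inserting detours.}
Let $u,v\in V_{j-2a}$ be distinct and $j$-close, at distance $d$. Take a $u$--$v$ walk $P$ in $S$ of cost at most $\sigma d\le 2d$ and cover it by strides. Starting from $u$, form as many groups of $r$ consecutive strides as possible without using the last stride. At most $r$ strides are left over.

Consider a group that covers a part of $P$ of cost $c$. One of its strides covers at most $c/r$, so its starting vertex $x$ has $\rho(x)<6c/r\le 12d/r$. Since $r\ge 48$, (\ref{eq:far}) gives $10\rho(x)<3d<\rho_j(x)$. We insert at $x$ the walk to $V_{j-a}$ given by the claim, followed by its reverse. This detour costs at most $8\rho(x)\le 48c/r\le\delta c$. Doing this once per group produces a $u$--$v$ walk $Q$ in $S\cup C$ of cost at most $\gamma\sigma d\le 2d$.

Cut $Q$ at the turning point of each detour; these points lie in $V_{j-a}$. Each piece consists of at most $2r$ strides and two halves of detours, so it has at most $4r+480\ell\le B^3$ edges. By (\ref{eq:far}) and Lemma~\ref{lem:keep}(ii), each piece with distinct ends can be replaced by an edge of $H_{j,a}$ of no greater length. Closed pieces are dropped. Neither change raises the cost.
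\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
We continue the induction on $j$. In the base case $j=1$ there is no width $a<j$, so no lower level is used. Throughout, $u,v$ are distinct and $j$-close, and $d=\dist_G(u,v)$.

\medskip\noindent\emph{Skeletons.}
Let $\tau(a)\le q$ be the number of widths $a'$ with $a\le a'<j$. We show, by decreasing width, that if $u,v\in V_{j-a}$ then $S_{j,a}$ has a $u$--$v$ walk of cost at most $\alpha\gamma^{\tau(a)}d$. If $a\ge j$, then by (\ref{eq:far}) and Lemma~\ref{lem:keep}(i) every edge of a shortest $u$--$v$ path in $G$ appears in $S_{j,a}$ with the same length, and this path costs $\alpha d$. If $a<j$, apply Lemma~\ref{lem:dichotomy} with $\sigma=\alpha\gamma^{\tau(2a)}$, noting that $\gamma\sigma=\alpha\gamma^{\tau(a)}\le\alpha_j<2$. The resulting walk in $H_{j,a}$ lies entirely in $V_{j-a}$. By (\ref{eq:far}) and Lemma~\ref{lem:keep}(i), each of its edges appears in $S_{j,a}$ with no greater length.

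\medskip\noindent\emph{The closure of width $1$.}
Let $u,v\in V_{j-1}$. We have just seen that $S_{j,1}$ contains a simple $u$--$v$ path of length at most $\alpha\gamma^q d\le 2d$. Its vertices belong to $\B_{j,1}(u)$, so there are at most $B^3$ of them. By (\ref{eq:far}) and Lemma~\ref{lem:keep}(ii), $C_{j,1}$ contains $(u,v)$ with length at most $\alpha\gamma^q d$.

\medskip\noindent\emph{Wider closures.}
Let $a=2^i<j$, so $i+1\le q$. Suppose that $C_{j,a}$ joins all distinct $j$-close $x,y\in V_{j-a}$ by an edge of length at most $\theta\alpha\dist_G(x,y)$, where $\theta=\gamma^{q(i+1)}$. Let $u,v\in V_{j-2a}$. By Lemma~\ref{lem:dichotomy}, $H_{j,a}$ has a $u$--$v$ walk of cost at most $\alpha\gamma^q d\le 2d$ whose internal vertices lie in $V_{j-a}$. Divide these vertices into three consecutive runs, according to whether the cost of the walk up to them lies in $[0,2d/3]$, $(2d/3,4d/3]$, or $(4d/3,2d]$.

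The first and last vertices $x,y$ of a nonempty run satisfy $4\dist_G(x,y)\le 8d/3<3d$, so they are $j$-close by (\ref{eq:far}). Replace the subwalk between them by the edge $(x,y)$ of $C_{j,a}$, or delete it if $x=y$. The length of that edge is at most $\theta$ times the cost of the subwalk. We obtain a walk in $H_{j,a}\cup C_{j,a}$ with at most seven edges and length at most
\[
\theta\alpha\gamma^q d=\alpha\gamma^{q(i+2)}d\le\alpha_j d\le 2d .
\]
By (\ref{eq:far}) and Lemma~\ref{lem:keep}(ii), $C_{j,2a}$ contains $(u,v)$ with at most this length. This establishes the supposition for width $2a$.

Finally, for $a\ge j$ we have $C_{j,2a}=C_{j,a}$ and $V_{j-2a}=V_{j-a}$, so nothing remains to be proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $s\ne t$. We reduce to small lengths by the usual rounding; see, e.g.,~\cite{KS97}. Let $W\ge1$ bound the edge lengths and let $N$ be the power of two in $[n^3,2n^3)$. For each power of two $D\in[1,2nW]$, let $G_D$ consist of the edges $e$ with $w(e)\le D$, with new lengths $\lfloor w(e)N/D\rfloor+1\in[1,n^4]$. The exponent of $D$ has $O(\log n)$ bits, and the new lengths can be read off the input in space $O(\log n)$. A walk of length $z$ in $G_D$ has length at most $zD/N$ in $G$.

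For every $D$ and every seed of Lemma~\ref{lem:hierarchy}, consider the graph $C_{L,2^q}$ built from $G_D$. Try all its ports at $s$ to find the length $z$ of the edge $(s,t)$, if that edge is present. Ports have $O(\log n)$ bits, since $2^q<2L$. Remember the choice that minimizes $zD/N$ and print its walk. If the edge is never present, report that $s$ and $t$ are disconnected. By Lemmas~\ref{lem:hierarchy} and~\ref{lem:space}, the space used is $O(\lambda\log n)$.

Suppose $d=\dist_G(s,t)$ is finite. If $d\ge 1$, take $D\in[d,2d)$ and a seed that is good for $G_D$. Then $\dist_{G_D}(s,t)\le dN/D+n$. As $V_{L-2^q}=V$, Theorem~\ref{thm:stretch} gives
\[
zD/N\le(1+\epsilon/2)(d+nD/N)\le(1+\epsilon/2)(1+2/n^2)\,d\le(1+\epsilon)d .
\]
If $d=0$, then $D=1$ gives $zD/N\le 2n/N<1$, so the printed walk has length $0$.

The walk has $n^{O(1)}$ edges. It can be turned into a path in logarithmic space by always continuing from the last occurrence of the current vertex. Composing the two algorithms preserves the space bound.
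\end{proof}

Running the algorithm on every pair in turn gives the following.

\begin{corollary}
For any constant $c$, all distances in a weighted undirected graph, and hence its diameter and radius, can be approximated within a factor $1+1/\log^c n$ in deterministic space $O(\log n\log\log n)$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $F$ be a directed graph on $N$ vertices with a loop at each vertex. Put $n=N^2$ and $k=\min\{N-1,\lfloor1/\epsilon(n)\rfloor\}$, so $k\to\infty$ and $\log k=\Theta(\log(1/\epsilon(n)))$. Form an undirected graph on $V(F)\times\{0,\ldots,k\}$ by joining $(x,i)$ to $(y,i+1)$ for each arc $(x,y)$, and pad it to $n$ vertices. The distance from $(x,0)$ to $(y,k)$ is $k$ if $F$ has an $x$--$y$ path of at most $k$ arcs. Otherwise it is at least $k+2>(1+\epsilon(n))k$. The assumed algorithm therefore computes the $k$th power of $F$ in space $o(\log N\log k)$. Composing it with itself $\lceil\log N/\log k\rceil$ times gives the transitive closure in space $o(\log^2 N)$.
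\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erew}]
Treat the $O(\log n)$ graphs $G_D$ in parallel, and for each pair output the least value of $\lfloor zD/N\rfloor$. Choose the values $g(v)$ of Lemma~\ref{lem:hierarchy} independently and uniformly. By a Chernoff bound each block fails with probability $e^{-\Omega(B)}$, so with high probability the hierarchy is good for every $G_D$.

Store each gate as adjacency arrays that record the ports at both ends of every edge. The leaves take $O(\log n)$ time. For another gate of width $a$, each vertex makes a private copy of its input arrays for each neighbor. It then lists its $B^{O(a)}$ routes of at most two edges, sorts them, and labels each route with the position of its end in the list. Finally it reads the label of each reverse route, whose address is given by the ports. Copying, sorting, and prefix sums on $B^{O(a)}$ items take $O(a\lambda)$ EREW time with $B^{O(a)}=n^{O(1)}$ processors. There are $\log^{O(1)}n$ gates, so copying a gate for each of its consumers takes $O(\lambda)$ time. If every gate starts as soon as its inputs are ready, Lemma~\ref{lem:width} bounds the total time by $O(\lambda\log n)$.
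\end{proof}

\section{Conclusion}

A Thorup-Zwick hopset is organized by sampling layers instead of distance scales, and this allows it to be evaluated with short local names. As a result, approximate shortest paths in undirected graphs need only nearly logarithmic space. For $1/n\le\epsilon\le1/\log n$ our bound is optimal unless Savitch's theorem can be improved.

For constant $\epsilon$ we do not reach $O(\log n)$ space, and our bound on the running time is $n^{O(\log\log n)}$, which is not polynomial. The factor $\log\log n$ has several sources, among them the seed of Lemma~\ref{lem:hierarchy}. The hardest to remove seems to be the accumulation of error over nearly $\log n$ levels, which forces each level to examine walks with polylogarithmically many hops. Can undirected distances be approximated within a constant factor in logarithmic space? Can they be approximated in polynomial time and polylogarithmic space simultaneously?

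\end{document}
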